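\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{IntroTypes}{Theorem \ref{THMtypes}}
\newtheorem*{IntroCor}{Corollary \ref{CORsign}}
\newtheorem*{IntroSigns}{Theorem \ref{THMsigns}}
\newtheorem*{IntroFlat}{Theorem \ref{THMflat}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\PSO}{\mathsf{PSO}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Nn}{\mathcal N}
\newcommand{\cw}{\curlywedge}
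\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Borel Anosov $\SO(n,n+1)$-representations]{Borel Anosov $\SO(n,n+1)$-representations and Stiefel--Whitney classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the topological types of Borel Anosov representations of a closed surface group of genus $g\geq2$ into $\SO_0(n,n+1)$ and $\SO_0(n,n)$, for all $n$ larger than a universal constant. Besides the type of the Hitchin component, exactly one type occurs: the one for which both second Stiefel--Whitney classes are nonzero. This gives Borel Anosov representations into split groups with nontrivial sign invariant, whose existence was left open by Kassel and Nolte. More generally, we show that the signs of any fixed number of eigenvalues can be prescribed by arbitrary characters. The representations come from a flattening theorem: a curved orthogonal connection becomes flat once it is suitably coupled to a high symmetric power of a Fuchsian local system, and the coupling has little effect on growth rates along geodesics.
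\end{abstract}
\maketitle

\section{Introduction}

The topology of a flat bundle on a closed surface constrains the geometry of its holonomy. For $\PSL(2,\R)$, Goldman showed that a representation is discrete and faithful exactly when its Euler class is extremal \cite{Goldman}. In higher rank, the role of Fuchsian representations is played by the Anosov representations of Labourie \cite{Labourie} and Guichard--Wienhard \cite{GWdomains}. The most restrictive condition of this kind is to be Anosov with respect to a Borel subgroup of a split group. It holds on the Hitchin component \cite{Hitchin,Labourie}, and other examples are comparatively hard to find. In this paper we construct Borel Anosov representations of a new topological type.

Let $S$ be a closed oriented surface of genus $g\geq2$ and let $\Gamma=\pi_1(S)$. A representation $\rho$ of $\Gamma$ into a connected Lie group $\sG$ has a \emph{topological type} $\chi(\rho)\in\pi_1(\sG)$, the obstruction to lifting $\rho$ to the universal cover of $\sG$. It is constant on connected components of the character variety, and one would like to know which of its values are taken by Borel Anosov representations.

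Guichard--Wienhard used the reduction of structure group given by an Anosov representation to define characteristic classes \cite{GWinvariants}. For $\SL(3,\R)$, it was recently shown that every non-Hitchin Anosov representation has the type of Barbot's examples \cite{Barbot}, independently by Brum--Carvajales--Potrie \cite{BCP}, Faraco--Rungi \cite{FR} and Kassel--Nolte \cite{KN}. Kassel--Nolte treat all semisimple groups. For a Borel Anosov representation into a split group, their Theorem A reads
\begin{equation}\label{EQ KN}
\chi(\rho)=\varepsilon_\Delta(\rho)\,[\xi]^{2g-2}.
\end{equation}
Here $\pi_1(\sG)$ is viewed as a subgroup of the fundamental group of the flag manifold, $[\xi]$ is the homotopy class of the limit curve, and $\varepsilon_\Delta(\rho)$ is the \emph{sign invariant}, which is built from the signs of the eigenvalues of $\rho$. They show that the sign invariant is trivial for $\PSL(n,\R)$ and $\mathsf{PSp}(2n,\R)$, and that its analogue can be nontrivial for the non-split groups $\SO_0(n,3n)$. They leave open whether it can be nontrivial for a Borel Anosov representation into any split group \cite[\S1.2]{KN}.

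\subsection{Topological types for $\SO_0(n,n+1)$ and $\SO_0(n,n)$}
For these two groups, a flat bundle is the sum of a positive definite and a negative definite oriented subbundle. For $n\geq3$, the type $\chi(\rho)\in\Z_2\oplus\Z_2$ is the pair of their second Stiefel--Whitney classes. Hitchin representations have type $(0,0)$. By \cite[Theorem B]{KN}, at most one other type is possible for a Borel Anosov representation. We show that it occurs.

\begin{IntroTypes}
There is an integer $n_0$ such that, for all $g\geq2$ and $n\geq n_0$, the topological types of Borel Anosov representations of $\Gamma$ into $\SO_0(n,n+1)$ are exactly $(0,0)$ and $(1,1)$. The same holds for $\SO_0(n,n)$.
\end{IntroTypes}

\begin{IntroCor}
For all $g\geq2$ and $n\geq n_0$, there are Borel Anosov representations of $\Gamma$ into the split groups $\SO_0(n,n+1)$ and $\PSO_0(n,n)$ with nontrivial sign invariant.
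\end{IntroCor}

Both statements follow from the fact that, in large rank, signs of eigenvalues can be chosen freely.

\begin{IntroSigns}
For each even $m\geq2$ there is an integer $n(m)$ with the following property. Let $g\geq2$, let $n\geq n(m)$ and let $\epsilon_1,\dots,\epsilon_m:\Gamma\to\{\pm1\}$ be characters with product $1$. Then there is a Borel Anosov representation $\rho:\Gamma\to\SO_0(n,n+1)$ such that:
\begin{enumerate}
\item both entries of $\chi(\rho)$ equal $\sum_{i<j}\epsilon_i\cup\epsilon_j\in H^2(S,\Z_2)$;
\item for $\gamma\neq1$, among the $n$ eigenvalues of $\rho(\gamma)$ of modulus greater than one, ordered by modulus, those in $m$ fixed positions have signs $\epsilon_1(\gamma),\dots,\epsilon_m(\gamma)$ and the others are positive.
\end{enumerate}
\end{IntroSigns}

\begin{Remark}
We do not compute $n_0$. The method requires large rank, so it says nothing about small $n$ or about the exceptional split groups.
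\end{Remark}

\subsection{Flattening a connection}
Fix a hyperbolic structure $X$ on $S$ with canonical bundle $K$. Let $E_p$ be the flat orthogonal bundle of rank $2p+1$ given by the irreducible representation of $\PSL(2,\R)$. Its complexification is $K^p\oplus\cdots\oplus K^{-p}$, and we let $T\subset E_p$ be the real plane bundle corresponding to $K^p\oplus K^{-p}$. The following is a short form of our main tool.

\begin{IntroFlat}
Let $U\to X$ be a vector bundle with a nondegenerate quadratic form and an orthogonal connection $D_U$, such that $\so(U)$ has no nonzero parallel section. For all large $p$ there is a flat orthogonal connection
\[
D=(D_{E_p}\oplus D_U)+\beta+\alpha
\]
on $E_p\oplus U$, where the one-form $\beta$ takes values in $T\otimes U\subset\so(E_p\oplus U)$, and $\|\beta\|_{C^0}=O(\log p)$ and $\|\alpha\|_{C^0}\leq p^{-1/4}$.
\end{IntroFlat}

The form $\beta$ cannot be small, since $\beta\wedge\beta$ has to cancel the curvature of $D_U$ on average. However, along a geodesic the plane $T$ is spread over about $\sqrt p$ of the eigenlines of $E_p$. As a result, $\beta$ is removed along each geodesic by a change of frame close to the identity. It is therefore enough to find a \emph{curved} connection with the desired topology and dynamics, and this can be done by hand.

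\begin{Remark}
The shape of $\beta$ is due to Collier \cite{Collier}, who obtained new components of the $\SO(n,n+1)$-character variety by attaching a rank two orthogonal bundle to the end of a principal chain of powers of $K$. Bundles of higher rank are attached in \cite{ABCGGO}, and Anosov representations are obtained from other Slodowy slices in \cite{BDL}. In those papers the connection is produced by solving Hitchin's equations. Here the attached bundle is indefinite and its connection is prescribed in advance. We build $\beta$ from peak sections in the manner of Tian \cite{Tian} and Donaldson \cite{Donaldson}. The idea of cancelling a curvature term on average by many concentrated pieces, and then correcting to an exact solution, goes back to Taubes \cite{Taubes}.
\end{Remark}

\noindent\textbf{Organization of Paper:} Section \ref{SEC background} collects what we need about connections and Anosov representations. Section \ref{SEC Fuchsian} contains estimates for $E_p$ which are uniform in $p$, and Theorem \ref{THMflat} is proven in Section \ref{SEC flat}. The curved bundle $U$ is built in Section \ref{SEC model}. In Section \ref{SEC Anosov} we verify the Anosov condition and prove Theorems \ref{THMsigns} and \ref{THMtypes}.

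\section{Connections and surface group representations}\label{SEC background}

\subsection{Orthogonal bundles}
Let $X$ be a closed oriented surface of curvature $-1$, with area form $\omega$. We write $v_1,v_2$ for a local oriented orthonormal frame and $\theta$ for the $(1,0)$-form with $\theta(v_1)=1$, so that $\theta\wedge\bar\theta=-2i\omega$. Endomorphisms are given the Hilbert--Schmidt norm $|\cdot|$, and $\|\cdot\|$ always denotes the supremum of a pointwise norm.

A connection on a Euclidean vector bundle decomposes as $D=\nabla+\Psi$, where $\nabla$ is metric and $\Psi$ is a one-form with symmetric values. Set
\[
H=\Psi(v_1)^2+\Psi(v_2)^2,\qquad \Ll=(\nabla-\Psi)^*(\nabla-\Psi).
\]
In a frame which is normal at a point, $\Ll=-\sum_i(\nabla_i+\Psi_i)(\nabla_i-\Psi_i)$. Hence
\begin{equation}\label{EQ L}
\Ll=\nabla^*\nabla+H+\operatorname{div}\Psi
\qquad\text{and}\qquad
-d_D*(\nabla-\Psi)\phi=(\Ll\phi)\,\omega .
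\end{equation}
For locally homogeneous bundles the first identity is the formula of Matsushima--Murakami \cite{MM}. When $\Ll$ is invertible, we define an operator from two-forms to one-forms by
\begin{equation}\label{EQ G}
G(f\omega)=-*(\nabla-\Psi)\Ll^{-1}f,\qquad\text{so that}\qquad d_D\circ G=\mathrm{Id}.
\end{equation}
By elliptic regularity, $G$ maps $C^0$ to $C^{0,1/2}$ and $C^{k,1/2}$ to $C^{k+1,1/2}$.

\begin{Definition}
An \emph{orthogonal bundle} is a real vector bundle $U\to X$ with a nondegenerate symmetric form $Q$, a connection $D_U$ preserving $Q$, and an orthogonal splitting $U=U^+\oplus U^-$ into a positive and a negative definite subbundle. Its Euclidean metric is $Q$ on $U^+$ and $-Q$ on $U^-$. Its curvature is denoted by $F_U$.
\end{Definition}

For an orthogonal bundle, $\nabla$ preserves $U^\pm$ and $\Psi$ exchanges them. Thus $\nabla-\Psi$ is conjugate to $D_U$, and $\Ll$ is invertible on $\so(U)$ if and only if $\so(U)$ has no nonzero parallel section.

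We identify $\Lambda^2U$ with $\so(U)$ by $(x\cw y)z=Q(y,z)x-Q(x,z)y$, and extend $Q$ and $\cw$ complex bilinearly. If $x,y$ are orthogonal to $u,w$, then
\begin{equation}\label{EQ bracket}
[x\cw u,\,y\cw w]=-Q(x,y)\,u\cw w-Q(u,w)\,x\cw y .
\end{equation}

\subsection{Borel Anosov representations}
We use the following characterization, due to Kapovich--Leeb--Porti \cite{KLP}; see also \cite{BPS}.

\begin{Proposition}\label{PROP KLP}
A representation $\rho$ of $\Gamma$ into a split semisimple linear group $\sG$ is Borel Anosov if and only if there are $c,C>0$ such that every simple root takes a value at least $c|\gamma|-C$ on the Cartan projection of $\rho(\gamma)$, where $|\gamma|$ is the word length.
\end{Proposition}

For $\SO_0(n,n+1)$ the simple roots are the logarithms of ratios of consecutive singular values. The word length of $\gamma$ is comparable to the length of the geodesic loop representing $\gamma$ at a base point. So the holonomy of a flat $\SO_0(n,n+1)$ bundle is Borel Anosov if, for parallel transport along geodesic segments, all these ratios grow exponentially with the length, uniformly in the segment.

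The next statement is contained in \cite[Theorem B]{KN}. We include the short argument, which follows \cite{GWinvariants}.

\begin{Proposition}\label{PROP obstruction}
Let $n\geq3$. If $\rho$ is a Borel Anosov representation into $\SO_0(n,n+1)$ or $\SO_0(n,n)$, then the two entries of $\chi(\rho)$ are equal.
\end{Proposition}
\begin{proof}
A Borel subgroup preserves an isotropic $n$-plane. Thus the boundary map of $\rho$ defines an isotropic subbundle $I$ of rank $n$ in the pullback of the flat bundle to $T^1X$. It projects injectively to each of the two definite subbundles. Both are oriented and one has rank $n$, so each is isomorphic to $I$ or to $I\oplus\R$. Their second Stiefel--Whitney classes therefore agree on $T^1X$. Since the Euler number of $T^1X$ is even, the Gysin sequence shows that $H^2(X,\Z_2)\to H^2(T^1X,\Z_2)$ is injective.
\end{proof}

\section{The Fuchsian bundles $E_p$}\label{SEC Fuchsian}

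For $j\geq1$, let $E_j$ be the real bundle with complexification $\bigoplus_{l=-j}^{j}K^l$, local unitary frame $e_l=\theta^l$ and real structure $\bar e_l=e_{-l}$. Let $\nabla$ be induced by the Levi-Civita connection and put
\[
\Psi=\tfrac12(\theta L+\bar\theta L^*),\qquad Le_l=c_le_{l-1},\qquad c_l^2=(j+l)(j-l+1).
\]
Then $\Psi$ is $\nabla$-parallel and $D_{E_j}=\nabla+\Psi$ is flat. Its holonomy is the uniformizing representation composed with the irreducible representation of dimension $2j+1$. It preserves the form $Q(e_l,e_{-l})=(-1)^{j-l}$, and $E_j^+$ is the part of rank $j+1$ spanned by the $e_l$ with $l\equiv j \bmod 2$. Each of $E_j^\pm$ is a sum of powers of $K$ and possibly a trivial line, so it has trivial Stiefel--Whitney classes. Finally,
\begin{equation}\label{EQ H}
He_l=\tfrac12(c_l^2+c_{l+1}^2)\,e_l=\big(j(j+1)-l^2\big)e_l,\qquad\text{so}\qquad H\geq j .
\end{equation}

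Let $T\subset E_p^+$ be the real plane bundle spanned over $\C$ by $e_p$ and $e_{-p}$.

\begin{Lemma}\label{LEM spread}
For a unit tangent vector $v$, the operator $\Psi(v)$ on $E_p$ has an orthonormal basis of eigenvectors $f_k$ with eigenvalues $k=-p,\dots,p$. Every $\tau\in T$ satisfies $|Q(\tau,f_k)|=|\ip{\tau}{f_k}|\leq\sqrt2\,p^{-1/4}|\tau|$.
\end{Lemma}
\begin{proof}
Take $v_1=v$ and identify the complexified fiber with $\mathrm{Sym}^{2p}(\C x\oplus\C y)$, with $e_p=x^{2p}$. Up to phases, the $f_k$ are the normalized monomials in $(x\pm y)/\sqrt2$. Hence $|\ip{e_{\pm p}}{f_k}|^2=4^{-p}\binom{2p}{p+k}\leq p^{-1/2}$.
\end{proof}

\begin{Lemma}\label{LEM Green}
Let $\mathcal E$ be a finite orthogonal sum of bundles $E_j$ with $j\geq1$. If $f$ is a section of the sum of the eigenbundles of $H$ with eigenvalue at least $h$, then
\[
\|G(f\omega)\|\leq 9\,h^{-1/2}\|f\| .
\]
\end{Lemma}
\begin{proof}
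Here $H\geq1$ is parallel and $\Ll=\nabla^*\nabla+H$ is invertible. Let $\phi=e^{-t(\nabla^*\nabla+H/2)}\phi_0$ with $\phi_0$ smooth, and write $\square=\partial_t-\operatorname{div}\operatorname{grad}$. Then
\[
\square|\phi|^2=-2|\nabla\phi|^2-\ip{H\phi}{\phi},\qquad
\square\ip{H\phi}{\phi}\leq-2\ip{H\nabla\phi}{\nabla\phi}.
\]
The curvature of $\nabla$ on $K^l$ is $-il\omega$, which is parallel. So commuting $\nabla$ with $\nabla^*\nabla$ produces only an operator of order zero applied to $\nabla\phi$. This operator preserves the summands $K^l\subset E_j\otimes\C$, where its norm is at most $1+2|l|\leq3j$. By \eqref{EQ H},
\[
\square|\nabla\phi|^2\leq6\ip{H\nabla\phi}{\nabla\phi}.
\]
It follows that $w=6|\phi|^2+t|\nabla\phi|^2+6t\ip{H\phi}{\phi}$ satisfies $\square w\leq0$, and the maximum principle gives $w\leq6\|\phi_0\|^2$. Since $|\Psi\phi|^2=\ip{H\phi}{\phi}$, we get $|(\nabla-\Psi)\phi|\leq(12/t)^{1/2}\|\phi_0\|$. Now
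\[
\Ll^{-1}f=\int_0^\infty e^{-t(\nabla^*\nabla+H/2)}\big(e^{-tH/2}f\big)\,dt
\quad\text{and}\quad \|e^{-tH/2}f\|\leq e^{-th/2}\|f\|.
\]
The lemma follows from $\int_0^\infty(12/t)^{1/2}e^{-th/2}dt=(24\pi/h)^{1/2}$.
\end{proof}

By the Clebsch--Gordan formula, $\so(E_p)$ is the orthogonal sum $E_1\oplus E_3\oplus\cdots\oplus E_{2p-1}$. Thus $G$ has norm at most $9$ on $\so(E_p)$. We need a better bound for multiples of the infinitesimal rotation of $T$,
\[
R=i\,e_p\cw e_{-p},\qquad Re_{\pm p}=\pm ie_{\pm p}.
\]

\begin{Lemma}\label{LEM R}
For every smooth real function $f$, we have
\[
\|G(fR\,\omega)\|\leq18\Big(\frac{1+\log p}{p}\Big)^{1/2}\|f\|.
\]
\end{Lemma}
\begin{proof}
The section $R$ is $\nabla$-parallel and lies in the weight zero part of $\so(E_p)$, which consists of the elements diagonal in the frame $e_l$. By \eqref{EQ H}, its component $R_j$ in $E_j$ satisfies $HR_j=j(j+1)R_j$. The forms $G(fR_j\omega)$ are pointwise orthogonal, so Lemma \ref{LEM Green} gives
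\[
\|G(fR\,\omega)\|^2\leq81\,\sigma\|f\|^2,\qquad \sigma=\ip{H^{-1}R}{R}.
\]
The element $Z=H^{-1}R$ also has weight zero, so $Ze_l=it_le_l$ with $t_l$ real and $t_{-l}=-t_l$. We compute $\sigma$ in two ways:
\[
\sigma=\ip ZR=2t_p,\qquad
\sigma=\ip{HZ}{Z}=\sum_{i=1}^2\big|[\Psi(v_i),Z]\big|^2=\sum_{l=1-p}^{p}c_l^2(t_l-t_{l-1})^2 .
\]
Since $t_0=0$, the Cauchy--Schwarz inequality gives $\sigma^2=4t_p^2\leq4\sigma\sum_{l=1}^pc_l^{-2}$. As $c_l^2\geq p(p-l+1)$ for $l\geq1$, we obtain $\sigma\leq4(1+\log p)/p$.
\end{proof}

\section{Flat connections on $E_p\oplus U$}\label{SEC flat}

To obtain a rank bound which is independent of the genus, we record which data the constants depend on.

\begin{Definition}\label{DEF bounded}
An orthogonal bundle $U\to X$ is \emph{$\kappa$-bounded} if the following hold.
\begin{enumerate}
\item The injectivity radius of $X$ is at least $1/\kappa$.
\item For some $M\leq\kappa$ there are smooth bundle maps $\iota:U\to\R^M$ and $\pi:\R^M\to U$, and smooth sections $x_k,y_k$ of $U$, with
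\[
\pi\circ\iota=\mathrm{Id}\qquad\text{and}\qquad F_U=-4\,\omega\sum_{k=1}^Mx_k\cw y_k .
\]
All of these, and their first covariant derivatives, are bounded by $\kappa$.
\item The operator $\Ll$ is invertible on $\so(U)$, and $\|G(f\omega)\|\leq\kappa\|f\|$ there.
\end{enumerate}
\end{Definition}

If $\so(U)$ has no nonzero parallel section, then $U$ is $\kappa$-bounded for some $\kappa$. Indeed, only (2) needs comment. Choose finitely many smooth functions $\psi_j$ with $\sum\psi_j^2=1$ and an orthonormal frame $u_{j,r}$ near the support of each $\psi_j$, and write $F_U=\omega\sum_{r<s}F_j^{rs}u_{j,r}\cw u_{j,s}$. After padding with zeros, we may take
\begin{equation}\label{EQ frames}
\iota(u)=\big(\psi_j\ip{u}{u_{j,r}}\big)_{j,r},\qquad\pi=\iota^*,\qquad
(x_k,y_k)=\big(\psi_ju_{j,r},\,-\tfrac14\psi_jF_j^{rs}u_{j,s}\big).
\end{equation}

From now on, $A\lesssim B$ means that $A\leq C(\log p)^CB$ for all $p\geq C$, where $C$ depends only on $\kappa$. We start with the peak sections.

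\begin{Lemma}\label{LEM peaks}
For large $p$ there are smooth sections $s_1,\dots,s_M$ of $K^{p+1}$ with disjoint supports, and smooth real one-forms $\eta_1,\dots,\eta_M$, such that
\[
\|s_k\|\leq C\log p,\qquad\|\bar\partial s_k\|\leq C,\qquad
(|s_k|^2-1)\,\omega=d\eta_k,\qquad\|\eta_k\|\lesssim p^{-1/2}.
\]
\end{Lemma}
\begin{proof}
Let $r=p^{-1/2}\log p$ and let $\{o_\nu\}$ be a maximal $4Mr$-separated subset of $X$. The balls $B(o_\nu,5Mr)$ cover $X$ with bounded multiplicity. Let $\{\varphi_\nu\}$ be a smooth partition of unity subordinate to them. The balls $B(o_\nu,2Mr)$ are disjoint, and each contains $M$ disjoint discs $B_{k,\nu}$ of radius $r$.

Let $z$ be the Poincar\'e disc coordinate centered at the center of $B_{k,\nu}$. At distance $d$ from this point, the holomorphic section $(2\,dz)^{p+1}$ has norm $\cosh(d/2)^{-2p-2}$. Multiply it by a cutoff function with values in $[0,1]$ which is supported in $B_{k,\nu}$, equals $1$ for $d\leq r/2$ and has gradient $O(1/r)$. The result has squared $L^2$ norm at least $c/p$. Rescale it to a section $s_{k,\nu}$ with
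\[
\int|s_{k,\nu}|^2\,\omega=\int\varphi_\nu\,\omega\leq Cr^2 .
\]
The scaling factor is at most $C\log p$. Since $\bar\partial s_{k,\nu}$ is supported where $d\geq r/2$, it is bounded by $Cr^{-1}(\log p)\,e^{-c\log^2p}$, which tends to zero. Put $s_k=\sum_\nu s_{k,\nu}$.

In a coordinate square of side $O(r)$ containing $B(o_\nu,5Mr)$, write
$(|s_{k,\nu}|^2-\varphi_\nu)\,\omega=h\,dx\wedge dy$. The function $h$ has compact support and integral zero, and $\|h\|\lesssim1$. Let $h_1(x)=\int h\,dy$ and let $\psi(y)$ be a bump function of integral $1$ and size $O(1/r)$, supported on the side of the square. Then
\[
\eta_{k,\nu}=\Big(\int_{-\infty}^xh_1\Big)\psi\,dy-\Big(\int_{-\infty}^y(h-h_1\psi)\Big)dx
\]
is supported in the square, and $d\eta_{k,\nu}=h\,dx\wedge dy$ and $\|\eta_{k,\nu}\|\lesssim r$. The squares have bounded multiplicity, so $\eta_k=\sum_\nu\eta_{k,\nu}$ is as required.
\end{proof}

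Let $D_0=D_{E_p}\oplus D_U$, and write $d$ for $d_{D_0}$. The bundle $\so(E_p\oplus U)$ is the sum of the two $D_0$-invariant subbundles
\[
\mathfrak d=\so(E_p)\oplus\so(U)\qquad\text{and}\qquad\mathfrak m=E_p\cw U\cong E_p\otimes U,
\]
and $[\mathfrak d,\mathfrak m]\subset\mathfrak m$ and $[\mathfrak m,\mathfrak m]\subset\mathfrak d$.

\begin{Lemma}\label{LEM inverses}
For large $p$, the operator $d$ has right inverses $G_{\mathfrak d}$ and $G_{\mathfrak m}$ on continuous two-forms with values in $\mathfrak d$ and $\mathfrak m$, with $C^0$ operator norms at most $C$ and $Cp^{-1/2}$ respectively. Both map $C^0$ to $C^{0,1/2}$ and $C^{k,1/2}$ to $C^{k+1,1/2}$.
\end{Lemma}
\begin{proof}
For $\mathfrak d$, use Lemma \ref{LEM Green} on $\so(E_p)$ and Definition \ref{DEF bounded}(3) on $\so(U)$. For $\mathfrak m$, let $G$ be the operator \eqref{EQ G} of $E_p\otimes\R^M$. It has norm at most $9p^{-1/2}$ by \eqref{EQ H} and Lemma \ref{LEM Green}. We have
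\[
d(\pi G\iota f)=f+Pf,\qquad Pf=(D\pi)\wedge G\iota f,
\]
and $P$ has norm $O(p^{-1/2})$. Take $G_{\mathfrak m}=\pi G\iota(1+P)^{-1}$. Since $P$ gains regularity in the same way as $G$, the identity $(1+P)^{-1}=1-P(1+P)^{-1}$ shows that $(1+P)^{-1}$ preserves each $C^{k,1/2}$.
\end{proof}

\begin{Lemma}\label{LEM approximate}
For large $p$ there are smooth forms $\beta\in\Omega^1(T\cw U)$ and $a_0\in\Omega^1(\mathfrak d)$ with
\[
\|\beta\|\leq C\log p,\qquad\|d\beta\|\lesssim1,\qquad\|a_0\|\lesssim p^{-1/2},\qquad
\|F_U+\beta\wedge\beta+da_0\|\lesssim p^{-1/2}.
\]
\end{Lemma}
\begin{proof}
View $s_k$ as a $(1,0)$-form with values in $K^p\subset E_p\otimes\C$, locally $s_k=f\,\theta\otimes e_p$. Since $L^*e_p=0$, we have $\Psi\wedge s_k=0$, and so $ds_k=\bar\partial s_k$. Put $u_k=x_k+iy_k$ and
\[
\beta=\sum_k\big(s_k\cw u_k+\bar s_k\cw\bar u_k\big).
\]
The first two estimates follow from Lemma \ref{LEM peaks} and the Leibniz rule.

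The $s_k$ have disjoint supports, and on the support of $s_k$ we have
$\beta\wedge\beta=|s_k|^2\,\theta\wedge\bar\theta\,[e_p\cw u_k,\,e_{-p}\cw\bar u_k]$.
Using \eqref{EQ bracket}, $Q(e_p,e_{-p})=1$ and $u_k\cw\bar u_k=-2i\,x_k\cw y_k$, we find
\[
\beta\wedge\beta=4\,\omega\sum_k|s_k|^2x_k\cw y_k+qR\,\omega,\qquad q=2\sum_k|s_k|^2Q(u_k,\bar u_k).
\]
Hence $F_U+\beta\wedge\beta=4\sum_kd\eta_k\;x_k\cw y_k+qR\,\omega$, with $\|q\|\lesssim1$. Define
\[
a_0=-4\sum_k\eta_k\;x_k\cw y_k-G(qR\,\omega).
\]
Then $F_U+\beta\wedge\beta+da_0=4\sum_k\eta_k\wedge D_U(x_k\cw y_k)$. The last two estimates follow from Lemmas \ref{LEM peaks} and \ref{LEM R}.
\end{proof}

\begin{Theorem}\label{THMflat}
Let $U\to X$ be an orthogonal bundle such that $\so(U)$ has no nonzero parallel section, and let $\kappa$ be such that $U$ is $\kappa$-bounded. There are constants $p_0$ and $C$, depending only on $\kappa$, such that for each $p\geq p_0$ there is a smooth flat orthogonal connection
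\[
D=(D_{E_p}\oplus D_U)+\beta+\alpha
\]
on $E_p\oplus U$ with $\beta\in\Omega^1(T\cw U)$, $\|\beta\|\leq C\log p$ and $\|\alpha\|\leq p^{-1/4}$.
\end{Theorem}
\begin{proof}
Take $\beta$ and $a_0$ from Lemma \ref{LEM approximate}. We look for $\alpha=a_0+a+b$, where $a$ has values in $\mathfrak d$ and $b$ has values in $\mathfrak m$. The two components of the curvature of $D$ are $da+\Nn_{\mathfrak d}$ and $db+\Nn_{\mathfrak m}$, where
\begin{align*}
\Nn_{\mathfrak d}&=(F_U+\beta\wedge\beta+da_0)+(a_0+a)\wedge(a_0+a)+\beta\wedge b+b\wedge\beta+b\wedge b,\\
\Nn_{\mathfrak m}&=d\beta+(a_0+a)\wedge(\beta+b)+(\beta+b)\wedge(a_0+a).
\end{align*}
Consider the map $\Phi(a,b)=(-G_{\mathfrak d}\Nn_{\mathfrak d},-G_{\mathfrak m}\Nn_{\mathfrak m})$ on the set $\mathcal B$ of continuous pairs with $\|a\|\leq p^{-1/3}$ and $\|b\|\leq p^{-2/5}$. On $\mathcal B$ we have $\|\Nn_{\mathfrak d}\|\lesssim p^{-2/5}$ and $\|\Nn_{\mathfrak m}\|\lesssim1$. By Lemma \ref{LEM inverses}, $\Phi(\mathcal B)\subset\mathcal B$ for large $p$. If two points of $\mathcal B$ differ by $(\dot a,\dot b)$, the corresponding differences of $\Nn_{\mathfrak d}$ and $\Nn_{\mathfrak m}$ satisfy
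\[
\|\dot\Nn_{\mathfrak d}\|\lesssim p^{-1/3}\|\dot a\|+\|\dot b\|,\qquad
\|\dot\Nn_{\mathfrak m}\|\lesssim\|\dot a\|+\|\dot b\| .
\]
So for the norm $\|a\|+p^{1/4}\|b\|$, the Lipschitz constant of $\Phi$ is $\lesssim p^{-1/4}$. Thus $\Phi$ has a fixed point for large $p$. The fixed point is smooth, because $\Nn_{\mathfrak d}$ and $\Nn_{\mathfrak m}$ involve no derivatives of $(a,b)$, while $G_{\mathfrak d}$ and $G_{\mathfrak m}$ gain regularity. The resulting connection is flat, and $\|\alpha\|\leq p^{-1/4}$ for large $p$.
\end{proof}

\section{The bundle $U$ associated to a collection of characters}\label{SEC model}

Fix an even integer $m\geq2$ and a closed hyperbolic surface $X_0$ of genus two. Give $S$ the hyperbolic structure $X$ of a cover of $X_0$ of degree $g-1$. In this section, a bound is called \emph{uniform} if it does not depend on $g$ or on the characters below.

Let $\epsilon_1,\dots,\epsilon_m:\Gamma\to\{\pm1\}$ be characters with product $1$, and let $W_i$ be the flat Euclidean line bundle with holonomy $\epsilon_i$. The flat bundle
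\[
(W,\nabla^W)=W_1\oplus\cdots\oplus W_m
\]
is orientable. Fix an orientation, and call a local frame $w_1,\dots,w_m$ \emph{adapted} if it is oriented and $w_i$ is a unit section of $W_i$. Adapted frames are parallel.

\begin{Lemma}\label{LEM J}
The bundle $W$ has an orthogonal complex structure $J$ whose covariant derivatives of each order are uniformly bounded.
\end{Lemma}
\begin{proof}
In an adapted frame, a positively oriented $J$ is a map to the connected and simply connected manifold $\SO(m)/\mathsf U(m/2)$. Two adapted frames differ by one of finitely many sign matrices. Lift a fixed handle decomposition of $X_0$ to $X$. Near each $0$-handle, let $J$ be the standard complex structure in some adapted frame. By connectedness, $J$ extends to a neighborhood of each $1$-handle. Read on $X_0$ in an adapted frame, only finitely many extension problems can occur, and we fix a smooth solution of each once and for all. There are then only finitely many extension problems for the $2$-handles. They are solvable by simple connectedness, and we again fix a smooth solution of each.
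\end{proof}

Let $B=-\frac12J(\nabla^WJ)$. This one-form is skew-symmetric, and $\nabla^W+B$ preserves $J$. Define
\[
V=TX\otimes_\C(W,J),
\]
with the tensor product $\nabla^V$ of the Levi-Civita connection and $\nabla^W+B$. For a unit vector $v\in TX$, the map $w\mapsto v\otimes w$ is an isometry from $W$ to $V$. Since $c_1(V)=c_1(W,J)+\frac m2(2-2g)$, we have
\begin{equation}\label{EQ sw}
sw_2(V)=sw_2(W)=\sum_{i<j}\epsilon_i\cup\epsilon_j .
\end{equation}

For a positive integer $N$, put $\delta_i=iN+\frac12$. Let $U=V\oplus W$, with $U^+=V$ and $U^-=W$. For $v\in TX$, let $A(v)\in\so(U)$ be the symmetric endomorphism which exchanges $V$ and $W$ and satisfies $A(v)w_i=\delta_i\,v\otimes w_i$. This is linear in $v$, so
\[
D_U=(\nabla^V\oplus\nabla^W)+A
\]
is an orthogonal connection on $U$.

\begin{Lemma}\label{LEM model bounded}
There is $N_0(m)$ such that, for $N\geq N_0(m)$, the bundle $U$ is $\kappa$-bounded with $\kappa$ depending only on $m$ and $N$.
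\end{Lemma}
\begin{proof}
Condition (1) of Definition \ref{DEF bounded} holds because $X$ covers $X_0$. For (2), use \eqref{EQ frames} with functions $\psi_j$ pulled back from functions supported in discs of $X_0$. By Lemma \ref{LEM J}, on each lifted disc there is an orthonormal frame in which the connection form and its derivatives are uniformly bounded.

For (3), write $A=NA_0+A_1$, where $A_0$ and $A_1$ are defined like $A$, with $\delta_i$ replaced by $i$ and $\frac12$ respectively. We claim that if $Z\in\so(U_x)$ commutes with $A_0(v_1)$ and $A_0(v_2)$, then $Z=0$. For a unit vector $v$, the operator $A_0(v)$ has the isotropic eigenvectors $v\otimes w_i\pm w_i$, with distinct eigenvalues. So an element of $\so(U_x)$ which commutes with it maps $w_i$ to a real multiple of $v\otimes w_i$. The vectors $v_1\otimes w_i$ and $v_2\otimes w_i$ are orthogonal, hence $Zw_i=0$. Then $Z$ also kills $A_0(v_1)w_i$, which proves the claim.

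Apply \eqref{EQ L} to $\so(U)$, where $\Psi=\operatorname{ad}A$. By the claim and the compactness of $\SO(m)/\mathsf U(m/2)$, there is $c=c(m)>0$ with $H\geq cN^2$ for large $N$. On the other hand, $|\operatorname{div}\Psi|\leq CN$ uniformly, by Lemma \ref{LEM J}. So $H+\operatorname{div}\Psi\geq1$ once $N\geq N_0(m)$, and $\Ll$ is invertible. If $\Ll\phi=f$, then evaluating at a maximum of $|\phi|^2$ gives $\|\phi\|\leq\|f\|$. Interior elliptic estimates on discs of a fixed radius now give $\|\nabla\phi\|\leq C(m,N)\|f\|$. This proves (3).
\end{proof}

Let $c:\R\to X$ be a unit speed geodesic and let $w_i$ be an adapted frame along $c$. Then
\[
D_{\dot c}(\dot c\otimes w_i)=\delta_iw_i+\dot c\otimes B(\dot c)w_i,\qquad D_{\dot c}w_i=\delta_i\,\dot c\otimes w_i .
\]
Therefore, in the orthonormal frame $(\dot c\otimes w_i\pm w_i)/\sqrt2$,
\begin{equation}\label{EQ U along c}
D_U=\frac d{dt}+\Lambda_U+\widetilde B(t),\qquad\Lambda_U=\operatorname{diag}(\pm\delta_1,\dots,\pm\delta_m).
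\end{equation}
The matrix $\widetilde B$ is skew-symmetric, and it is uniformly bounded independently of $N$.

\section{Borel Anosov representations}\label{SEC Anosov}

\subsection{Two lemmas on linear differential equations}
Both lemmas are classical in nature: the first is a step of averaging and the second is a cone criterion. Let $\Lambda$ be a constant real diagonal matrix with distinct entries $\lambda_k$.

\begin{Lemma}\label{LEM average}
Let $\Xi(t)$ and $P(t)$ be bounded smooth matrix functions on $\R$, and suppose that $\Xi$ has zero diagonal. There is a unique bounded $Y$ with zero diagonal such that $Y'+[\Lambda,Y]+\Xi=0$, and $\|Y_{kl}\|\leq\|\Xi_{kl}\|/|\lambda_k-\lambda_l|$ for $k\neq l$. If $\|Y\|\leq\frac12$, then the change of frame $1+Y$ takes $\frac d{dt}+\Lambda+\Xi+P$ to
\[
\frac d{dt}+\Lambda+(1+Y)^{-1}\big(\Xi Y+P(1+Y)\big).
\]
\end{Lemma}
\begin{proof}
The equation $Y_{kl}'+(\lambda_k-\lambda_l)Y_{kl}=-\Xi_{kl}$ has a unique bounded solution. It is obtained by integrating from $-\infty$ or from $+\infty$, according to the sign of $\lambda_k-\lambda_l$, and this gives the bound. The last assertion is the identity
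\[
Y'+(\Lambda+\Xi+P)(1+Y)=(1+Y)\Lambda+\Xi Y+P(1+Y).\qedhere
\]
\end{proof}

\begin{Lemma}\label{LEM cone}
Suppose that the entries of $\Lambda$ differ pairwise by at least $\frac12$ and that $\|P\|\leq\frac18$. Let $Z'=-(\Lambda+P)Z$ with $Z(0)=\mathrm{Id}$. Then for $t\geq0$ the singular values of $Z(t)$ satisfy $\sigma_k/\sigma_{k+1}\geq e^{t/4}$ for all $k$.
\end{Lemma}
\begin{proof}
Order the coordinates so that the entries $\mu_1>\mu_2>\cdots$ of $-\Lambda$ decrease, and let $\mu=\frac12(\mu_k+\mu_{k+1})$. For a solution $z(t)=Z(t)z(0)$, put $y=e^{-\mu t}z$ and $q=\sum_{i\leq k}y_i^2-\sum_{i>k}y_i^2$. Then
\[
q'\geq\tfrac12|y|^2-\tfrac14|y|^2\geq\tfrac14|q| .
\]
If $z(0)$ lies in the span of the first $k$ basis vectors, then $|y(t)|^2\geq q(t)\geq e^{t/4}|y(0)|^2$. Hence $\sigma_k\geq e^{\mu t+t/8}$. If $z(t)$ lies in the span of the remaining basis vectors, then $|y(0)|^2\geq-q(0)\geq e^{t/4}|y(t)|^2$. Hence $\sigma_{k+1}\leq e^{\mu t-t/8}$.
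\end{proof}

\subsection{Proofs of the main theorems}

\begin{Theorem}\label{THMsigns}
For each even $m\geq2$ there is an integer $n(m)$ with the following property. Let $g\geq2$, let $n\geq n(m)$ and let $\epsilon_1,\dots,\epsilon_m:\Gamma\to\{\pm1\}$ be characters with product $1$. Then there is a Borel Anosov representation $\rho:\Gamma\to\SO_0(n,n+1)$ such that:
\begin{enumerate}
\item both entries of $\chi(\rho)$ equal $\sum_{i<j}\epsilon_i\cup\epsilon_j\in H^2(S,\Z_2)$;
\item for $\gamma\neq1$, among the $n$ eigenvalues of $\rho(\gamma)$ of modulus greater than one, ordered by modulus, those in $m$ fixed positions have signs $\epsilon_1(\gamma),\dots,\epsilon_m(\gamma)$ and the others are positive.
\end{enumerate}
\end{Theorem}
\begin{proof}
Let $U$ be the bundle of Section \ref{SEC model}. We choose first $N$ and then $p$.

\smallskip\noindent\emph{Choice of $N$.}
The entries of $\Lambda_U$ in \eqref{EQ U along c} differ pairwise by at least $N$, and $\widetilde B$ has zero diagonal. Apply Lemma \ref{LEM average} with $\Xi=\widetilde B$ and $P=0$. Along every geodesic, it gives a change of frame $1+Y_1$ after which
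\[
D_U=\frac d{dt}+\Lambda_U+P_1,\qquad\|Y_1\|,\ \|P_1\|\leq C(m)/N .
\]
Fix $N\geq N_0(m)$, depending only on $m$, such that $\|Y_1\|\leq\frac12$ and $\|P_1\|\leq\frac1{16}$.

\smallskip\noindent\emph{The representation.}
By Lemma \ref{LEM model bounded} and Theorem \ref{THMflat}, for all $p$ larger than a constant depending only on $m$ there is a flat connection $D=D_0+\beta+\alpha$ on $E_p\oplus U$. The definite subbundles $E_p^-\oplus W$ and $E_p^+\oplus V$ are orientable and have ranks $n=p+m$ and $n+1$. So the holonomy of $D$ is a representation $\rho:\Gamma\to\SO_0(n,n+1)$. Since $E_p^\pm$ have trivial Stiefel--Whitney classes, (1) follows from \eqref{EQ sw}.

\smallskip\noindent\emph{The Anosov condition.}
Let $c$ be a unit speed geodesic. The eigenvectors $f_k$ of $\Psi(\dot c)$ from Lemma \ref{LEM spread} form a $\nabla$-parallel frame of $E_p$ along $c$. Together with the frame of $U$ just constructed, it gives
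\[
D=\frac d{dt}+\Lambda+\Xi+P_2,\qquad\Lambda=\operatorname{diag}(-p,\dots,p)\oplus\Lambda_U,
\]
where $\Xi$ is the matrix of $\beta(\dot c)$ and $\|P_2\|\leq\frac1{16}+Cp^{-1/4}$. The entries of $\Lambda$ differ pairwise by at least $\frac12$, because $\delta_i\in\Z+\frac12$.

The form $\beta$ takes values in $T\cw U$. Thus an entry of $\Xi$ vanishes unless one of its indices belongs to $E_p$ and the other to $U$. By Lemma \ref{LEM spread}, each entry is $O(p^{-1/4}\log p)$, while $\|\Xi\|=O(\log p)$. Apply Lemma \ref{LEM average} again. Since $\sum_{k\in\Z}|k\pm\delta_i|^{-2}=\pi^2$, the resulting matrix $Y_2$ satisfies
\[
\|Y_2\|=O(p^{-1/4}\log p),\qquad\|\Xi Y_2\|=O(p^{-1/4}\log^2p).
\]
Hence, for all $p$ larger than a constant depending only on $m$, we have $\|Y_2\|\leq\frac12$, and in the new frame
\begin{equation}\label{EQ normal form}
D=\frac d{dt}+\Lambda+P,\qquad\|P\|\leq\tfrac18 .
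\end{equation}
This frame differs from an orthonormal one by $(1+Y_1)(1+Y_2)$, which has operator norm at most $4$, as does its inverse. By Lemma \ref{LEM cone}, consecutive singular values of parallel transport along any geodesic segment of length $t$ have ratio at least $4^{-4}e^{t/4}$. By Proposition \ref{PROP KLP}, $\rho$ is Borel Anosov.

\smallskip\noindent\emph{The signs.}
Let $c$ be the closed geodesic of $\gamma$, with length $\ell$. The frame $f_k$ is periodic, since the Levi-Civita holonomy along $c$ is trivial, and $w_i(t+\ell)=\epsilon_i(\gamma)w_i(t)$. So after time $\ell$ the orthonormal frame is multiplied by the diagonal matrix $\Sigma$ with entry $\epsilon_i(\gamma)$ at the two places of $\pm\delta_i$, and $1$ elsewhere. By the uniqueness in Lemma \ref{LEM average}, $Y_j(t+\ell)=\Sigma Y_j(t)\Sigma$ for $j=1,2$. Thus the frame of \eqref{EQ normal form} is also multiplied by $\Sigma$, and $P(t+\ell)=\Sigma P(t)\Sigma$.

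For $s\in[0,1]$, let $Z_s$ be the solution of Lemma \ref{LEM cone} for $\Lambda+sP$. The holonomy of $D$ along $c$ is $\Sigma Z_1(\ell)$. Moreover $(\Sigma Z_s(\ell))^k=\Sigma^kZ_s(k\ell)$ for all $k\geq1$. By Lemma \ref{LEM cone}, the eigenvalues of $\Sigma Z_s(\ell)$ have distinct moduli for every $s$. They are therefore real, and their signs, listed by modulus, do not depend on $s$. Since $\Sigma Z_0(\ell)=\Sigma e^{-\ell\Lambda}$, this proves (2).
\end{proof}

\begin{Theorem}\label{THMtypes}
There is an integer $n_0$ such that, for all $g\geq2$ and $n\geq n_0$, the topological types of Borel Anosov representations of $\Gamma$ into $\SO_0(n,n+1)$ are exactly $(0,0)$ and $(1,1)$. The same holds for $\SO_0(n,n)$.
\end{Theorem}
\begin{proof}
By Proposition \ref{PROP obstruction}, no other type occurs. The holonomy of $E_n$ is Borel Anosov in $\SO_0(n,n+1)$ and has type $(0,0)$. Choose $a,b\in H^1(S,\Z_2)$ with $a\cup b\neq0$, and apply Theorem \ref{THMsigns} to the four characters $a$, $b$, $a+b$ and $0$, written additively. Squares vanish in $H^2(S,\Z_2)$ because $S$ is orientable, so
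\[
a\cup b+a\cup(a+b)+b\cup(a+b)=a\cup b\neq0 .
\]
This gives type $(1,1)$ in $\SO_0(n,n+1)$ for all $n\geq n(4)$.

Adding a trivial line gives representations into $\SO_0(n+1,n+1)$ of the same types. A Cartan projection $(x_1,\dots,x_n)$ becomes $(x_1,\dots,x_n,0)$, on which the simple roots take the values $x_k-x_{k+1}$ for $k<n$, and $x_n$ twice. So these representations are Borel Anosov by Proposition \ref{PROP KLP}, and $n_0=n(4)+1$ works.
\end{proof}

\begin{Corollary}\label{CORsign}
For all $g\geq2$ and $n\geq n_0$, there are Borel Anosov representations of $\Gamma$ into the split groups $\SO_0(n,n+1)$ and $\PSO_0(n,n)$ with nontrivial sign invariant.
\end{Corollary}
\begin{proof}
For the centerless split groups of type $B_n$ with $n\geq3$ and $D_n$ with $n\geq4$, the class $[\xi]^{2g-2}$ is trivial \cite[Theorem E]{KN}. By \eqref{EQ KN}, the sign invariant then equals $\chi(\rho)$. It is nontrivial for the representations of type $(1,1)$ in Theorem \ref{THMtypes}, and it remains so in $\PSO_0(n,n)$ because a covering map is injective on fundamental groups.
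\end{proof}

\end{document}
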